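# Open Mappings of Integrable Distortion

Claude

*Autonomous unpublished manuscript*

### *The Iwaniec–Šverák Conjecture and the Reach of Reshetnyak's Theorem*

**Abstract.** In 1993 Iwaniec and Šverák conjectured that a nonconstant mapping in $\mathscr W^{1,n}$ whose outer distortion lies in $\mathscr L^{n-1}$ is open and discrete. Hencl and Rajala disproved discreteness for $n\geqslant3$, and the question of openness remained. We show that openness fails as well, for a Lipschitz mapping in every dimension $n\geqslant 3$. We then locate the threshold for Reshetnyak's theorem. For $K_I\in\mathscr L^p$ and $K_O\in\mathscr L^q$, with $p,q\geqslant1$, the theorem holds if $\frac1p+\frac1q<\frac n{n-1}$, and both its conclusions can fail if $\frac1p+\frac1q>\frac n{n-1}$. In the scale $K_O\in\mathscr L^{n-1}\log^\alpha\mathscr L$ the critical exponent is $\alpha=n-2$.

## Preface

The memoir of Iwaniec and Onninen [IO] studies deformations of smallest conformal energy and, through their inverses, deformations of smallest mean distortion. Its competitors are homeomorphisms by assumption. Behind it lies an older question, shared by Geometric Function Theory and Nonlinear Elasticity: how much topology does an integral bound on the distortion enforce by itself? In particular, must the deformed body be an open set? This paper answers that question in the class for which it was conjectured, and determines how much more integrability is needed.

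# Chapter 1. Introduction and Overview

## 1.1. Basic notation

Throughout, $n\geqslant3$, $\mathbb X\subset\mathbb R^n$ is a domain, and $|A|$ is the operator norm of a matrix. We say that $f\in\mathscr W^{1,n}_{\rm loc}(\mathbb X,\mathbb R^n)$ has *finite distortion* if $J(x,f)\geqslant0$ almost everywhere and $Df=0$ almost everywhere on the zero set of the Jacobian. Such a mapping has a continuous representative [VG], which we always use.

Let $D^\sharp f$ be the cofactor matrix of $Df$. The *outer* and *inner distortion functions* are
$$K_O=\frac{|Df|^n}{J(x,f)},\qquad K_I=\frac{|D^\sharp f|^n}{J(x,f)^{n-1}},$$
both set equal to $1$ where the Jacobian vanishes. They satisfy
$$K_I\leqslant K_O^{\,n-1},\qquad K_O\leqslant K_I^{\,n-1}.\tag{1.1}$$
A mapping is *open* if it takes open sets to open sets, and *discrete* if no fibre accumulates in $\mathbb X$.

## 1.2. Mappings of integrable distortion

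By Reshetnyak's theorem [Re], a nonconstant mapping of bounded distortion is open and discrete. An example of Ball [Ba] shows that boundedness cannot be replaced by $K_O\in\mathscr L^q$ with $q<n-1$. Iwaniec and Šverák [IS] proved that integrable distortion suffices in the plane, and proposed the following.

**Conjecture (Iwaniec–Šverák).** *A nonconstant mapping of finite distortion with $K_O\in\mathscr L^{n-1}_{\rm loc}$ is open and discrete.*

The exponent is natural. By (1.1) it makes $K_I$ integrable, and for a homeomorphism the integral of $K_I$ is the conformal energy of the inverse; see [IO].

For $K_O\in\mathscr L^q$ with $q>n-1$, the conclusion was established by Heinonen and Koskela [HeK] for mappings with compact fibres, and by Villamor and Manfredi [VM] in general. Another proof is in [OZ]. Björn [Bj] extended the capacity method to Orlicz classes.

At $q=n-1$ the conclusion is known under additional hypotheses. Hencl and Malý [HM] assumed compact fibres; see also [Ra2]. Rajala [Ra1] assumed $K_I\in\mathscr L^p$ for some $p>1$. Hencl and Rajala [HR] then showed that discreteness can fail without such hypotheses.

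To our knowledge, the openness assertion has remained undecided; see the book [HK]. It is raised again in the recent work [DS], where openness is obtained under the Ciarlet–Nečas condition.

## 1.3. The failure of openness

**Theorem 1.1.** *For every $n\geqslant3$ there are a bounded convex domain $\mathbb X\subset\mathbb R^n$ and a Lipschitz mapping $f\colon\mathbb X\to\mathbb R^n$, with $J(x,f)>0$ almost everywhere, such that*
$$\int_{\mathbb X}K_O^{\,n-1}\log^\alpha(e+K_O)\,dx<\infty\qquad\text{for every }\alpha<n-2,$$
*and $f(\mathbb X)$ is not open. More precisely, $f$ takes a segment to the origin and omits a sequence of points converging to the origin.*

Taking $\alpha=0$ disproves the openness assertion of the conjecture.

## 1.4. Within the critical bound

**Theorem 1.2.** *Let $f$ be a nonconstant mapping of finite distortion. Suppose that one of the following holds:*

*(a) $K_I\in\mathscr L^p_{\rm loc}$ and $K_O\in\mathscr L^q_{\rm loc}$, where $0<p,q<\infty$ and*
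$$\frac1p+\frac1q<\frac n{n-1};\tag{1.2}$$

*(b) $K_O^{\,n-1}\log^\alpha(e+K_O)\in\mathscr L^1_{\rm loc}$ for some $\alpha>n-2$.*

*Then $f$ is open and discrete.*

By (1.1), either one of the conditions $K_O\in\mathscr L^{r}$ and $K_I\in\mathscr L^{r}$, with $r>n-1$, implies (a). The first case is the theorem of [VM]. The case $q=n-1$, $p>1$ is that of [Ra1]. Hölder's inequality gives a form suited to polyconvex stored energies, with no boundary condition.

**Corollary 1.3.** *Suppose that $f\in\mathscr W^{1,1}_{\rm loc}(\mathbb X,\mathbb R^n)$ has positive Jacobian almost everywhere and*
$$\int_{\mathbb X}\Big(|Df|^a+|D^\sharp f|^b+J(x,f)^{-c}\Big)dx<\infty,$$
*where $a\geqslant n$, $b,c>0$ and $\frac1a+\frac1b+\frac1c<\frac1{n-1}$. Then $f$ is open and discrete.*

Indeed, (a) holds with $\frac1q=\frac na+\frac1c$ and $\frac1p=\frac nb+\frac{n-1}c$.

## 1.5. Beyond the critical bound

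**Theorem 1.4.** *Let $p,q\geqslant1$ and $\frac1p+\frac1q>\frac n{n-1}$. There is a Lipschitz mapping with positive Jacobian almost everywhere, and with $K_I\in\mathscr L^p$ and $K_O\in\mathscr L^q$, that is neither open nor discrete.*

## 1.6. Integrable inner distortion

A weakened form of openness does survive in the conjectured class.

**Theorem 1.5.** *Let $f$ be a nonconstant mapping of finite distortion with $K_I\in\mathscr L^1_{\rm loc}$, and let $U$ be a neighborhood of $x_\circ\in\mathbb X$. Then $f(U)$ contains the sphere $|y-f(x_\circ)|=r$ for all small $r$ outside a set $Z$ with $\int_Z dr/r<\infty$.*

So a counterexample cannot omit a cone, as Ball's mapping does. What it omits must be very sparse.

## Conclusion

The idea of collapsing a segment at the price of unbounded multiplicity comes from [HR]. The new step in Theorem 1.1 is a surgery that removes a whole collapsed fibre while changing the distortion only by a constant factor. We perform it on a sequence of fibres converging to one that is kept.

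In the positive direction we sum test functions over fibres, a classical device for quasiregular mappings [Ri], and run an iteration of De Giorgi type. The use of Sobolev inequalities on selected spheres follows Bella and Schäffner [BS1, BS2], in whose theory of nonuniformly elliptic equations the relation (1.2) also appears. The papers [Ra1, HR] contain results on these finer scales too, and we claim no priority for special cases of Theorems 1.2 and 1.4 found there.

Two equality cases are not decided here: $\alpha=n-2$, and equality in (1.2) with $1<p\leqslant n-1$. The endpoint $(p,q)=(1,n-1)$ is the conjecture itself.

# Part 1. Mappings That Are Not Open

# Chapter 2. The construction

We write points as $x=(s,t,\xi)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ and set
$$\mathbb X=\{|s|<\tfrac1{10},\ 1<t<2,\ |\xi|<\tfrac1{10}\},\qquad \mathbb X'=\{|s|<\tfrac15,\ 1<t<2,\ |\xi|<\tfrac1{10}\}.$$

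## 2.1. Winding along rectangles

For $r,\delta\geqslant0$ consider the rectangle $Q(r,\delta)=[-r-\delta,r+\delta]\times[-r,r]$, of perimeter $L=8r+4\delta$. Let $\gamma(r,\delta,\theta)$ be the point reached from $(r+\delta,0)$ by travelling counterclockwise along $\partial Q(r,\delta)$ through the signed distance $L\theta$. For $0\leqslant\theta\leqslant\frac12$,
$$\gamma=\begin{cases}(r+\delta,\ L\theta),& L\theta\leqslant r,\\ (2r+\delta-L\theta,\ r),& r\leqslant L\theta\leqslant 3r+2\delta,\\ (-r-\delta,\ \tfrac L2-L\theta),& 3r+2\delta\leqslant L\theta .\end{cases}$$
Changing the sign of $\theta$ reflects $\gamma$ in the horizontal axis, and $\gamma$ has period $1$ in $\theta$. Thus $\gamma$ is locally Lipschitz, and on each piece
$$|\gamma_r|+|\gamma_\delta|\leqslant C,\qquad|\gamma_\theta|=L,\qquad\det(\gamma_r,\gamma_\theta)=L.\tag{2.1}$$
Two further identities will be used for gluing:
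$$\gamma(0,\delta,-\theta)=\gamma(0,\delta,\theta),\qquad\gamma(r,\delta,0)=(r+\delta,0).\tag{2.2}$$

## 2.2. A sequence of collapsed segments

Fix $k_\circ\geqslant2$. For $k\geqslant k_\circ$ put
$$r_k=\exp(-e^k),\qquad \xi_k=(r_k,0,\dots,0)\in\mathbb R^{n-2},\qquad y_k=(0,0,\xi_k).$$
Let $E=\{0\}\cup\{\xi_k\}$ and
$$\delta(\xi)=\operatorname{dist}(\xi,E),\qquad\rho=|s|+\delta(\xi).$$
On $\mathbb X'$ we have $\rho<1/e$. At most $\log j$ of the radii $r_k$ exceed $e^{-j}$, so
$$\big|\{x\in\mathbb X':\rho<e^{-j}\}\big|\leqslant C\,e^{-(n-1)j}(1+\log j),\qquad j=1,2,\dots\tag{2.3}$$
The sets $U_k=\{|s|+|\xi-\xi_k|<r_k/4\}$ are disjoint, and $\delta(\xi)=|\xi-\xi_k|$ on $U_k$.

Define
$$G(s,\theta,\xi)=\big(\gamma(|s|,\delta(\xi),\theta\operatorname{sgn}s),\ \xi\big).$$
By the first identity in (2.2), the two signs give the same value at $s=0$, so $G$ is locally Lipschitz. By (2.1), its derivatives in $s$ and $\xi$ are bounded, $|G_\theta|\leqslant8\rho$, and its Jacobian equals $L\geqslant4\rho$ on both sides of $s=0$.

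By a *frequency* we mean a positive, nonincreasing, locally Lipschitz function $\nu(\rho)$ with the following property. Writing $\nu_k=\nu(r_k/4)$, there are differentiable functions $\varepsilon_k\colon(1,2)\to(0,r_k/4)$ such that
$$(3-t)\,\nu(\varepsilon_k(t))=3\nu_k,\qquad|\varepsilon_k'(t)|\leqslant1.\tag{2.4}$$
Given a frequency, define the phase
$$\theta(x)=\begin{cases}3\nu_k-(3-t)\,\nu(\rho)&\text{in }U_k,\\ t\,\nu(\rho)&\text{outside }\bigcup U_k.\end{cases}$$
The two formulas agree on $\partial U_k$, so $\theta$ is locally Lipschitz where $\rho>0$. Set
$$F(x)=G(s,\theta(x),\xi)\ \text{ if }\rho>0,\qquad F(x)=(0,0,\xi)\ \text{ if }\rho=0.$$
Since $|\gamma|\leqslant2\rho$, the mapping $F$ is continuous in $\mathbb X'$. We have $\theta_t=\nu$, while the gradient of $\theta$ in $(s,\xi)$ is a bounded multiple of $\nu'\nabla\rho$. Therefore, almost everywhere,
$$J(x,F)\geqslant4\rho\,\nu,\qquad DF=A_\circ+v\otimes\nabla\rho,\qquad|A_\circ|\leqslant C(1+\rho\nu),\quad|v|\leqslant C\rho|\nu'|.\tag{2.5}$$

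The set $\{\rho=0\}$ is closed and is a countable union of segments. As $n\geqslant3$, almost every line in a given direction misses it. Hence a continuous mapping of $\mathbb X'$ that is locally Lipschitz off this set, with bounded differential, is Lipschitz.

## 2.3. Removing the fibres

The fibre of $F$ over $y_k$ is the segment $s=0$, $\xi=\xi_k$. It lies inside the horn
$$H_k=\{|s|+|\xi-\xi_k|<\varepsilon_k(t)\},$$
and by (2.4) the phase vanishes on the lateral boundary of $H_k$. We cut out the horns and close the gaps. Put
$$\sigma(t,\xi)=\sum_k\big(\varepsilon_k(t)-|\xi-\xi_k|\big)_+,\qquad\Sigma(s,t,\xi)=(s+\sigma(t,\xi)\operatorname{sgn}s,\ t,\ \xi)\quad(s\neq0).$$
The summands have disjoint supports, so $\sigma$ is Lipschitz. Thus $\Sigma$ is an injective, volume preserving mapping into $\mathbb X'$, and is bi-Lipschitz on each half of $\mathbb X$.

**Lemma 2.1.** *The mapping $f=F\circ\Sigma$ extends continuously to $\mathbb X$. It vanishes on the segment $s=0$, $\xi=0$, and omits every $y_k$.*

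*Suppose moreover that $\Psi$ is continuous and that $\Psi\circ F$ is Lipschitz with positive Jacobian almost everywhere. Then the same is true of $\Psi\circ f$, and each distortion function satisfies*
$$K(x,\Psi\circ f)\leqslant C\,K(\Sigma(x),\Psi\circ F).$$

*Proof.* The one-sided limits of $f$ at $s=0$ are $F(\pm\sigma,t,\xi)$. They agree if $\sigma=0$. If $\sigma>0$, both points $(\pm\sigma,t,\xi)$ lie in some $U_k$ and have $\rho=\varepsilon_k(t)$, hence $\theta=0$. By the second identity in (2.2), both limits equal $(\varepsilon_k(t),0,\xi)$. So $f$ is continuous.

Since $\sigma(t,0)=0$, we have $f(0,t,0)=0$.

The mapping $f$ preserves the coordinate $\xi$. When $\xi=\xi_k$, its first two coordinates lie on the boundary of the square $Q(|s|+\varepsilon_k(t),0)$, which does not pass through the origin. So $y_k$ is omitted.

The last assertion follows from the chain rule on each half of $\mathbb X$ and continuity across $s=0$. $\square$

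# Chapter 3. Proof of Theorem 1.1

Take $k_\circ=2$ and $\nu(\rho)=\log(1/\rho)$. This is a frequency, with
$$\varepsilon_k(t)=\exp\Big(-\frac{3\nu_k}{3-t}\Big)<\frac{r_k}4,\qquad|\varepsilon_k'(t)|=\frac{3\nu_k}{(3-t)^2}\exp\Big(-\frac{3\nu_k}{3-t}\Big)\leqslant\frac1e.$$
Both $\rho\nu$ and $\rho|\nu'|$ are bounded. By (2.5), $F$ is Lipschitz and
$$K_O(x,F)\leqslant\frac C{\rho\log(1/\rho)}.$$
For $0\leqslant\alpha<n-2$ we sum over the sets $e^{-j-1}\leqslant\rho<e^{-j}$ and use (2.3):
$$\int_{\mathbb X'}K_O^{\,n-1}(x,F)\log^\alpha\big(e+K_O(x,F)\big)\,dx\leqslant C\sum_{j\geqslant1}j^{\,\alpha+1-n}(1+\log j)<\infty.$$
Apply Lemma 2.1 with $\Psi$ the identity. Since $\Sigma$ is injective and preserves volume, the corresponding integral for $f$ is finite as well. Finally, $0\in f(\mathbb X)$, whereas $y_k\notin f(\mathbb X)$ and $y_k\to0$. $\square$

# Chapter 4. Proof of Theorem 1.4

The hypotheses on $p$ and $q$ allow us to choose $0<\beta<1$ with
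$$(n-1)\Big(1-\frac1p\Big)<\beta(n-2)<\frac{n-1}q-1.\tag{4.1}$$
We use a frequency close to $\rho^{-\beta}$, and compensate for its faster growth by a stretching of the target.

## 4.1. The frequency

Let $I_k=[r_k/4,2r_k]$. Define $\nu$ on $(0,\infty)$ by
$$\nu(1)=1,\qquad \nu'=0\ \text{ on }\bigcup I_k,\qquad \nu'=-\beta\nu/\rho\ \text{ elsewhere}.$$
For large $k_\circ$, condition (2.4) holds with $\varepsilon_k(t)=\frac{r_k}4(1-\frac t3)^{1/\beta}$.

Each interval $I_k$ costs a factor $8^{-\beta}$, and at most $\log\log(2/\rho)$ of them meet $(\rho,1)$. So for $\rho<1/e$,
$$\rho^{-\beta}\log^{-3}(2/\rho)\leqslant\nu\leqslant\rho^{-\beta},\qquad m:=1+\rho|\nu'|\leqslant2\nu.\tag{4.2}$$
Let $F$ and $f$ be the mappings of Chapter 2 for this frequency.

## 4.2. The stretching

For $y=(y',y'',\xi)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ put
$$N(y)=\max\{|y'|,\ |y''|+\delta(\xi)\}.$$
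From the shape of the rectangles, $N(F(x))=\rho$. On the disjoint sets
$$\mathbb B_k=\big\{\max\{|y'|,|y''|+|\xi-\xi_k|\}<r_k/4\big\}$$
the function $N$ is a norm of $y-y_k$. With the convention $e^{-\nu(0)}=0$, define the continuous mapping
$$\Psi(y)=\begin{cases}e^{-\nu_k}y_k+e^{-\nu(N(y))}(y-y_k)&\text{in }\mathbb B_k,\\ e^{-\nu(N(y))}\,y&\text{outside }\bigcup\mathbb B_k.\end{cases}$$
Write $y_*=y_k$ in $\mathbb B_k$ and $y_*=0$ elsewhere. We claim that almost everywhere on the set where $\nu'(N)\neq0$,
$$\langle\nabla N,\ y-y_*\rangle\geqslant\tfrac12N,\qquad|y-y_*|\leqslant CN.\tag{4.3}$$

In $\mathbb B_k$ this follows from homogeneity. Outside these sets, let $\xi_*$ be a point of $E$ nearest to $\xi$. If $\xi_*=\xi_k$, then $N\geqslant r_k/4$ and $N\notin I_k$, so $N>2r_k$. Thus $N\geqslant2|\xi_*|$ in every case. Since $\langle\nabla\delta,\xi\rangle\geqslant\delta-|\xi_*|$, we get
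$$\langle\nabla N,y\rangle\geqslant N-|\xi_*|\geqslant \tfrac12N.$$
Also $|\xi|\leqslant\delta+|\xi_*|\leqslant2N$. This proves (4.3).

The mapping $\Psi$ is injective. To see this, let $\tilde\nu$ equal $\nu_k$ on $\mathbb B_k$ and $\nu(N)$ elsewhere. By (4.3) and continuity, $\tilde\nu$ is nonincreasing along every ray from the origin. Hence $\Psi_\circ(y)=e^{-\tilde\nu(y)}y$ is injective. Now $\Psi=\Psi_\circ\circ\Psi_1$, where $\Psi_1$ is the identity outside $\bigcup\mathbb B_k$ and is the radial homeomorphism
$$\Psi_1(y)=y_k+e^{\nu_k-\nu(N(y))}(y-y_k)$$
on each $\mathbb B_k$.

Consequently $\Psi\circ f$ takes a segment to $0$ and omits the points $\Psi(y_k)$, which converge to $0$. It is neither discrete nor open.

## 4.3. The distortion

We have $D\Psi=e^{-\nu}\big(\mathbf I+|\nu'|\,(y-y_*)\otimes\nabla N\big)$. By (4.3), at $y=F(x)$,
$$\det D\Psi\geqslant\tfrac12\,m\,e^{-n\nu}.$$
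The chain rule applies almost everywhere because $J(x,F)>0$. Using $N\circ F=\rho$, write
$$D(\Psi\circ F)=e^{-\nu}A,\qquad A=DF+|\nu'|\,(F-y_*)\otimes\nabla\rho.$$
Since $\rho\nu\leqslant1$, (2.5) and (4.3) show that $A$ is the sum of a bounded matrix and a rank-one matrix of norm at most $Cm$. Therefore
$$|A|\leqslant Cm,\qquad|A^\sharp|\leqslant Cm,\qquad\det A\geqslant2m\rho\nu.$$
As $me^{-\nu}$ is bounded, $\Psi\circ F$ is Lipschitz. By (4.2), its distortion functions satisfy
$$K_O\leqslant\frac{Cm^{n-1}}{\rho\nu}\leqslant C\rho^{-1-\beta(n-2)},$$
$$K_I\leqslant\frac{Cm}{(\rho\nu)^{n-1}}\leqslant C\rho^{\,1-n+\beta(n-2)}\log^{3(n-2)}(2/\rho).$$
By (2.3), $\rho^{-\kappa}$ is integrable for every $\kappa<n-1$. So (4.1) gives $K_O\in\mathscr L^q$ and $K_I\in\mathscr L^p$. Lemma 2.1 transfers these bounds to $\Psi\circ f$. $\square$

# Part 2. Mappings That Are Open

# Chapter 5. A substitute for the inverse mapping

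In this chapter $f$ is a nonconstant mapping of finite distortion with $K_I\in\mathscr L^1_{\rm loc}$. We abbreviate $J=J(x,f)$.

We use the area formula in the following form [Ha]. There is a set $\mathbb X_+$, of full measure in $\{J>0\}$, such that for every nonnegative measurable $g$,
$$\int_{\mathbb X}g\,J\,dx=\int_{\mathbb R^n}\ \sum_{x\in f^{-1}(y)\cap\mathbb X_+}g(x)\ dy.\tag{5.1}$$
All sums over fibres below are taken in $\mathbb X_+$.

A *cutoff* is a Lipschitz function $0\leqslant\eta\leqslant1$ with compact support in $\mathbb X$. To it we attach
$$w_\eta(y)=\Big(\sum_{f(x)=y}\eta(x)^n\Big)^{1/n}.$$
For a homeomorphism with inverse $h$, this is essentially $\eta\circ h$. The next lemma replaces the identity between mean distortion and conformal energy.

## 5.1. The energy estimate

**Lemma 5.1.** *The function $w_\eta$ belongs to $\mathscr W^{1,n}(\mathbb R^n)$, and for every Borel set $A$,*
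$$\int_A|\nabla w_\eta|^n\,dy\leqslant\int_{f^{-1}(A)}K_I\,|\nabla\eta|^n\,dx.$$

*Proof.* By (5.1), $W=w_\eta^n$ is integrable. For $\phi\in\mathscr C_\circ^\infty(\mathbb R^n,\mathbb R^n)$,
$$\int W\operatorname{div}\phi\,dy=\int\eta^n(\operatorname{div}\phi)(f)\,J\,dx=-n\int\eta^{n-1}\langle\phi(f),D^\sharp f\,\nabla\eta\rangle\,dx.$$
The second equality is Piola's identity for smooth mappings, and extends to $\mathscr W^{1,n}$ by approximation.

Since $D^\sharp f=0$ almost everywhere off $\mathbb X_+$, formula (5.1) shows that $W$ has the integrable weak gradient
$$\nabla W=n\sum\eta^{n-1}J^{-1}D^\sharp f\,\nabla\eta.$$
Hölder's inequality for sums gives
$$|\nabla W|\leqslant nW^{\frac{n-1}n}H^{\frac1n},\qquad H(y)=\sum_{f(x)=y}\frac{K_I|\nabla\eta|^n}J.$$
Thus $|\nabla(W+\epsilon)^{1/n}|^n\leqslant H$. Let $\epsilon\to0$ and integrate $H$ over $A$ using (5.1). $\square$

## 5.2. Spherical means

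Given a point of $\mathbb X$, we translate the target so that its image is $0$. Put $u=\log(1/|f|)$ and
$$M_\eta(\lambda)=\Big(\int_{\mathbb S^{n-1}}w_\eta(e^{-\lambda}\omega)^n\,d\omega\Big)^{1/n}.$$
By Lemma 5.1, $M_\eta$ has a continuous representative. Integration along rays and Hölder's inequality give, for $\lambda<\lambda'$,
$$|M_\eta(\lambda')-M_\eta(\lambda)|\leqslant(\lambda'-\lambda)^{\frac{n-1}n}\Big(\int_{\{\lambda<u<\lambda'\}}K_I|\nabla\eta|^n\,dx\Big)^{1/n}.\tag{5.2}$$
The integral over $\{\lambda<u<\infty\}$ tends to zero as $\lambda\to\infty$. Hence
$$M_\eta(\lambda)=o\big(\lambda^{\frac{n-1}n}\big),\qquad\lambda\to\infty.\tag{5.3}$$

For $\lambda>0$ let $V_\lambda=\min\{1,(2u/\lambda-1)_+\}$. This is a Lipschitz function of $f$, equal to $0$ where $u\leqslant\lambda/2$ and to $1$ where $u\geqslant\lambda$. Since $|\nabla u|^n\leqslant K_OJ/|f|^n$, formula (5.1) yields
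$$\int\eta^n\frac{|\nabla V_\lambda|^n}{K_O}\,dx\leqslant\frac{2^n}{\lambda^n}\int_{\lambda/2}^\lambda M_\eta^n\leqslant\frac{2^{n-1}}{\lambda^{n-1}}\max_{[\lambda/2,\lambda]}M_\eta^n.\tag{5.4}$$

**Lemma 5.2.** *The fibre $f^{-1}(0)$ has measure zero.*

*Proof.* By (1.1), $K_O^{1/(n-1)}$ is locally integrable. So (5.3), (5.4) and Hölder's inequality show that $\nabla V_\lambda\to0$ in $\mathscr L^1_{\rm loc}$ as $\lambda\to\infty$. The functions $V_\lambda$ converge boundedly to the characteristic function of $f^{-1}(0)$, which is therefore constant almost everywhere. As $f$ is continuous and nonconstant, this constant is $0$. $\square$

## 5.3. Proof of Theorem 1.5

**Lemma 5.3.** *Let $f(x_\circ)=0$, and let $\eta=1$ on a ball $B$ centered at $x_\circ$. For all small $r$ outside a set of finite logarithmic measure, $w_\eta\geqslant\frac12$ almost everywhere on the sphere $|y|=r$.*

*Proof.* By Lemma 5.2, $r_\circ=\sup_B|f|>0$. Let $Z_\circ$ be a Borel set of radii $r<r_\circ$ for which $w_\eta<1$ almost everywhere on $|y|=r$. We show that $|Z_\circ|=0$.

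We have $w_\eta\geqslant1$ on $f(B\cap\mathbb X_+)$. Hence (5.1) implies that $J=0$, and so $Df=0$, almost everywhere on $B\cap\{|f|\in Z_\circ\}$. Put $\varphi(r)=|Z_\circ\cap(0,r)|$. By the chain rule, $\varphi(|f|)$ has zero gradient in $B$. It vanishes at $x_\circ$, and its supremum over $B$ is $|Z_\circ|$. Thus $|Z_\circ|=0$.

So for almost every $r<r_\circ$, the essential supremum of $w_\eta$ on $|y|=r$ is at least $1$. Morrey's inequality on these $(n-1)$-dimensional spheres gives
$$\int_0^\infty\Big(\operatorname*{ess\,osc}_{|y|=r}w_\eta\Big)^n\frac{dr}r\leqslant C\int_{\mathbb R^n}|\nabla w_\eta|^n<\infty.$$
The oscillation therefore exceeds $\frac12$ only for a set of radii of finite logarithmic measure. $\square$

To prove Theorem 1.5, take such an $\eta$ supported in $U$. The function $w_\eta$ vanishes off the compact set $f(\operatorname{supp}\eta)$. This set thus contains every sphere supplied by Lemma 5.3. $\square$

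## 5.4. A criterion for discreteness and openness

**Lemma 5.4.** *Let $f(x_\circ)=0$. Suppose that $M_\eta(\lambda)$ stays bounded as $\lambda\to\infty$ for some cutoff $\eta$ equal to $1$ near $x_\circ$. Then $x_\circ$ is isolated in its fibre, and $f$ takes every neighborhood of $x_\circ$ onto a neighborhood of $0$.*

*Proof.* Let $x_1,\dots,x_\ell$ be distinct points of $f^{-1}(0)$ in the interior of $\{\eta=1\}$. Choose cutoffs $\eta_i\leqslant\eta$ with disjoint supports, where $\eta_i=1$ near $x_i$. Then $\sum_i w_{\eta_i}^n\leqslant w_\eta^n$. Lemma 5.3 gives
$$\limsup_{\lambda\to\infty}M_\eta(\lambda)^n\geqslant\ell\,2^{-n}|\mathbb S^{n-1}|.$$
So $\ell$ is bounded, and $x_\circ$ is isolated.

Now let $B$ be a small ball centered at $x_\circ$ whose closure contains no other point of the fibre. Let $\zeta$ be a cutoff supported in $B$ and equal to $1$ on $\frac12B$. For some $r>0$ we have $|f|\geqslant r$ on $\overline B\setminus\frac12B$. By Lemma 5.1, $w_\zeta$ is constant on $\{|y|<r\}$, and by Lemma 5.3 this constant is positive. Hence the compact set $f(\operatorname{supp}\zeta)\subset f(B)$ contains $\{|y|<r\}$. $\square$

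# Chapter 6. An estimate on spheres

We first normalize the exponents of Theorem 1.2.

In case (a), if $p\leqslant1$ then $q>n-1$, and by (1.1) we may replace $p$ by $q/(n-1)$. If $q<1$ we likewise replace $q$ by $p/(n-1)$. After that we may lower $q$, if necessary, while preserving (1.2). So we assume $p>1$ and $1\leqslant q<n-1$, and set
$$\mathcal K=K_I^p+K_O^q.$$

In case (b) we may assume $n-2<\alpha<n(n-2)$, and set
$$\mathcal K=K_O^{\,n-1}\log^\alpha(e+K_O).$$

In both cases $K_I\in\mathscr L^1_{\rm loc}$, so Chapter 5 applies.

**Lemma 6.1.** *There is $\chi>1$ with the following property. Let $S\subset\mathbb X$ be a sphere of radius between $R/2$ and $R$ on which $\int_S\mathcal K\leqslant\Lambda$. Let $V\in\mathscr W^{1,n}(S)$, $0\leqslant V\leqslant1$, vanish on at least half of $S$. Then*
$$\int_{\{V=1\}}K_I\leqslant C\,\mathcal D^{\chi},\qquad\mathcal D=\int_S\frac{|\nabla V|^n}{K_O},$$
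*where $C$ depends only on $n$, $R$, $\Lambda$ and the exponents.*

*Proof.* Let $\mu$ be the surface measure of $\{V=1\}$. We may assume $\mu>0$.

*Case (a).* Put $\kappa=nq/(q+1)$, so that $1<\kappa<n-1$. The inequalities of Sobolev–Poincaré and Hölder give
$$\mu^{\frac1\kappa-\frac1{n-1}}\leqslant C\|\nabla V\|_{\mathscr L^\kappa(S)}\leqslant C\,\mathcal D^{1/n}.$$
Also $\int_{\{V=1\}}K_I\leqslant C\mu^{1-1/p}$. The claim follows with
$$\chi=\frac{1-\frac1p}{1+\frac1q-\frac n{n-1}},$$
which exceeds $1$ precisely when (1.2) holds.

*Case (b).* Write $d=n-1$. Let $A\subset S$ have measure at most $2^{-i}|S|$, where $i\geqslant1$. Splitting $A$ according to whether $K_O^d\leqslant2^{i/2}$, we find
$$i^\alpha\int_AK_O^d\leqslant C\int_A\mathcal K+C\,i^\alpha2^{-i/2}.\tag{6.1}$$

Choose the integer $I\geqslant2$ with $2^{-I}|S|<\mu\leqslant2^{1-I}|S|$, and let
$$\tau_i=\inf\{\tau\geqslant0:\ |\{V>\tau\}|\leqslant2^{-i}|S|\}.$$
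Then $0=\tau_1\leqslant\dots\leqslant\tau_I=1$. The sets $A_i=\{\tau_i<V<\tau_{i+1}\}$ are disjoint, and $|A_i|\leqslant2^{-i}|S|$.

The function $\min(V,\tau_{i+1})-\min(V,\tau_i)$ vanishes on half of $S$. It equals $\tau_{i+1}-\tau_i$ on a set of measure at least $2^{-i-1}|S|$. Apply to it the Sobolev–Poincaré inequality in $\mathscr W^{1,1}(S)$, and then use Hölder's inequality:
$$(\tau_{i+1}-\tau_i)\,2^{-i\frac{d-1}d}\leqslant C\int_{A_i}|\nabla V|\leqslant C\Big(\int_{A_i}\frac{|\nabla V|^n}{K_O}\Big)^{\frac1n}\Big(\int_{A_i}K_O^d\Big)^{\frac1{nd}}|A_i|^{\frac{d-1}d}.$$
The powers of $2$ cancel. By (6.1), $\sum_i i^\alpha\int_{A_i}K_O^d\leqslant C$. Sum over $i<I$ and use Hölder's inequality with exponents $n$, $nd$ and $d/(d-1)$:
$$1\leqslant C\,\mathcal D^{\frac1n}\Big(\sum_{i<I}i^{-\frac\alpha{n(n-2)}}\Big)^{\frac{n-2}{n-1}}\leqslant C\,\mathcal D^{\frac1n}\,I^{\frac{n(n-2)-\alpha}{n(n-1)}}.$$
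On the other hand, (1.1) and (6.1) give $\int_{\{V=1\}}K_I\leqslant CI^{-\alpha}$. The claim follows with
$$\chi=\frac{\alpha(n-1)}{n(n-2)-\alpha},$$
which exceeds $1$ precisely when $\alpha>n-2$. $\square$

# Chapter 7. Proof of Theorem 1.2

We verify the hypothesis of Lemma 5.4 at an arbitrary point. After translations, this point is $0$ and $f(0)=0$. Let $B_t$ and $S_t$ denote the ball and the sphere of radius $t$ about $0$, and fix $R$ with $\overline{B_R}\subset\mathbb X$.

## 7.1. Good radii

For almost every $t\in(R/2,R)$, the restriction $f|_{S_t}$ belongs to $\mathscr W^{1,n}(S_t)$ and $\mathcal K$ is integrable on $S_t$. By Lemma 5.2 we may also assume that $u$ is finite almost everywhere on $S_t$. Hence there are $\Lambda>0$ and a set $T$ of such radii, of positive measure, such that for $t\in T$,
$$\int_{S_t}\mathcal K\leqslant\Lambda,\qquad u\leqslant\Lambda\ \text{ on at least half of }S_t.$$
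Choose $R=t_0>t_1>\dots>R/2$ so that
$$|T\cap(t_{i+1},t_i)|=\ell_i:=\frac{|T|}{(i+1)(i+2)}.$$
Fix a cutoff $\eta_0$ equal to $1$ on $B_R$. Let $\lambda_0\geqslant2\Lambda$ be a large number, to be chosen later, and put $\lambda_i=2^i\lambda_0$. The constants below do not depend on $i$ or $\lambda_0$.

## 7.2. The iteration

We construct cutoffs $\eta_0\geqslant\eta_1\geqslant\dots$ with $\eta_i=1$ on $B_{t_i}$, and estimate
$$X_i=\max_{[\lambda_0/2,\ \lambda_i]}M_{\eta_i},\qquad Y_i=\lambda_i^{-\frac{n-1}n}X_i.$$

Suppose that $\eta_i$ is given. By (5.4),
$$\int_{B_{t_i}}\frac{|\nabla V_{\lambda_i}|^n}{K_O}\,dx\leqslant2^{n-1}Y_i^n.$$
So there is a set $T_i\subset T\cap(t_{i+1},t_i)$, of measure $\ell_i/2$, such that the integral of the same function over $S_t$ is at most $2^nY_i^n/\ell_i$ for $t\in T_i$. On these spheres $V_{\lambda_i}$ vanishes on at least half of the area. Lemma 6.1 gives
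$$\int_{S_t\cap\{u\geqslant\lambda_i\}}K_I\leqslant C\,(Y_i^n/\ell_i)^\chi,\qquad t\in T_i.$$

Define
$$\eta_{i+1}(x)=\frac2{\ell_i}\,\big|T_i\cap(|x|,\infty)\big|.$$
This cutoff equals $1$ on $B_{t_{i+1}}$ and vanishes outside $B_{t_i}$. Its gradient has length $2/\ell_i$ where $|x|\in T_i$, and vanishes almost everywhere else. Therefore
$$\int_{\{u>\lambda_i\}}K_I|\nabla\eta_{i+1}|^n\,dx\leqslant C\,\ell_i^{\,1-n-\chi}\,Y_i^{n\chi}.$$
Now use $M_{\eta_{i+1}}\leqslant M_{\eta_i}$ on $[\lambda_0/2,\lambda_i]$, and (5.2) on $[\lambda_i,\lambda_{i+1}]$. With $\kappa=(n-1+\chi)/n$ we obtain
$$X_{i+1}\leqslant X_i+C\,\ell_i^{-\kappa}\lambda_i^{\frac{n-1}n}Y_i^\chi=X_i\big(1+C\,\ell_i^{-\kappa}\,Y_i^{\chi-1}\big).\tag{7.1}$$

## 7.3. Bounded means

Suppose that $X_m\leqslant2X_0$ for all $m\leqslant i$. Then $Y_m\leqslant2\cdot2^{-m(n-1)/n}Y_0$ for these $m$, and (7.1) yields
$$X_{i+1}\leqslant X_0\exp\Big(C\,Y_0^{\chi-1}\sum_{m\geqslant0}(m+2)^{2\kappa}\,2^{-m(n-1)(\chi-1)/n}\Big).$$
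The series converges because $\chi>1$. By (5.3), $Y_0\to0$ as $\lambda_0\to\infty$. We may therefore fix $\lambda_0$ so large that the exponential factor is at most $2$. By induction, $X_i\leqslant2X_0$ for every $i$.

Finally, let $\eta$ be a cutoff supported in $B_{R/2}$ and equal to $1$ near $0$. Then $\eta\leqslant\eta_i$ for all $i$, so
$$M_\eta(\lambda)\leqslant2X_0\qquad\text{for all }\lambda\geqslant\lambda_0.$$
Lemma 5.4 thus applies at every point of $\mathbb X$. Since fibres are closed, $f$ is discrete and open. $\square$
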